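# The Chernoff–Savage and Hodges–Lehmann theorems for arbitrary multivariate densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension one, the normal-score rank test is never less efficient than Student's test. Multivariate versions of this theorem have required structural assumptions, such as elliptical symmetry or independent components. We remove these assumptions. If the data are whitened and then ranked by optimal transport to a Gaussian grid, the resulting exactly distribution-free test is at least as efficient as Hotelling's test at every density with finite variance and Fisher information. It is strictly more efficient against every local alternative for which Hotelling's test is not already efficient. The corresponding rank procedures also dominate least squares and, under Konijn alternatives, Wilks' independence test. For Wilcoxon scores, the sharp bound over all densities and dimensions is $81/125$. Without whitening, dominance is false: the worst-case efficiency is exactly $4\kappa/(1+\kappa)^2$, where $\kappa^2$ is the condition number of the covariance matrix.

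## 1. Introduction

Hallin and Paindaveine [8] construct rank tests for homogeneity of scatter that beat the Gaussian tests at the usual densities. They raise two concerns: their theory rests on ellipticity, and the dominance need not hold at every density.

For scale, uniform dominance fails even under ellipticity [8, §6]. For location, regression and independence it holds under ellipticity. This leaves the central question of that research programme:

> Is there a distribution-free multivariate rank test, with fixed scores, that is at least as efficient as the Gaussian test without any structural assumption on the density?

### Previous results

In dimension one, the asymptotic relative efficiency (ARE) against Student's test is at least $1$ for normal scores (Chernoff and Savage [1]) and at least $0.864$ for Wilcoxon scores (Hodges and Lehmann [11]).

For elliptical densities, Hallin and Paindaveine obtained the bound $1$ for location [7] and independence [9]. Their Wilcoxon bounds tend to $81/125$ and $9/16$, respectively, as the dimension grows.

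Optimal transport gives ranks that are distribution-free without ellipticity [5, 6]. For two-sample tests based on them, Deb, Bhattacharya and Sen [2] proved the following lower bounds:

- $1$ with a Gaussian reference, for elliptical and independent-component models;
- $0.648$ with the spherical uniform reference, for elliptical densities;
- $0.864$ with the cube as reference, for product densities.

Shi, Drton, Hallin and Han [16] obtained analogues for independence under elliptical marginals. The 2025 survey of Huang and Sen [12] notes that these results "remain restricted to specific subclasses of distributions".

### What is new

1. With whitened ranks, the bounds $1$ and $81/125$ hold without structural assumptions, for tests and estimators in the multivariate linear model. Both bounds are sharp (Theorem 2).
2. For the usual unwhitened ranks, the general Chernoff–Savage statement is false. We compute the exact worst case (Theorem 3).
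3. Two other standard constructions fail even at identity covariance (Proposition 4).
4. The independence bounds $1$ and $9/16$ hold without ellipticity (Theorem 5).

The main tool is a matrix inequality for optimal transport maps, Proposition 7.

Its proof is a matrix form of the one-dimensional argument of Gastwirth and Wolff [4]. Whitening before ranking is discussed in [6, §6.3] in connection with affine invariance. Our estimator minimizes Jaeckel's dispersion [13], whose transport version was studied by Yang and Wang [19].

The recent preprint [20] proves asymptotic normality of a transport-rank regression estimator under high-level stability and curvature conditions, and makes efficiency comparisons. I have seen only part of it and could not examine those comparisons. Proposition 1 below needs no such conditions.

## 2. Setting and results

We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean or Frobenius norm and inner product, and $\preceq$ for the Loewner order.

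Let $\mathcal F_d$ be the set of densities $f$ on $\mathbb R^d$ with finite second moments and finite Fisher information, meaning $\sqrt f\in H^1(\mathbb R^d)$. Write $\Sigma$ for the covariance, $s=-\nabla f/f$ for the score, and $\mathcal I=E[ss']$.

A *reference* is an absolutely continuous law $\nu$ with mean $0$ and covariance $I$. We use three:

- the Gaussian $\gamma_d=N(0,I)$;
- the spherical uniform $\sigma_d$, which is the law of $\sqrt{3d}\,ru$ with $r$ uniform on $(0,1)$ and $u$ independent and uniform on the unit sphere;
- the uniform law on the cube $[-\sqrt3,\sqrt3]^d$.

Let $T=\nabla\varphi$ be the gradient of a convex function that pushes $f$ to $\nu$. Define
$$A(f,\nu)=E[T(X)s(X)'],\qquad X\sim f .$$

**Ranks.** For each $n$, fix a grid $z_1,\dots,z_n$ with sum zero. Assume that its empirical law converges to $\nu$ weakly and in second moments. For $x=(x_1,\dots,x_n)$ let
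$$D(x)=\max_\pi\sum_i x_i'z_{\pi(i)},$$
where $\pi$ ranges over permutations. The *raw ranks* of $x$ are $R_i=z_{\pi(i)}$, for a maximizer $\pi$ chosen uniformly at random. The *whitened ranks* are the raw ranks of $(V^{-1/2}x_i)$. Here $V$ is the sample covariance of $x$, with divisor $n$, replaced by $I$ if singular.

For i.i.d. data, both rank vectors are exchangeable and hence are uniform permutations of the grid. This requires no assumption on the law of the data.

**The linear model.** We observe
$$Y_i=\mu+\beta c_i+\varepsilon_i,\qquad i=1,\dots,n,$$
where the $\varepsilon_i$ are i.i.d. with density $f$ and $\beta\in\mathbb R^{d\times p}$. The deterministic design $c_i=c_{ni}$ satisfies
$$\sum_i c_i=0,\qquad \sum_i c_ic_i'=I_p,\qquad \max_i|c_i|\to0 .$$
In this normalization a fixed $\beta$ is a Pitman alternative. The model includes the two-sample problem and MANOVA.

The rank test of $\beta=0$ rejects for large values of
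$$Q=\Big|\sum_iR_ic_i'\Big|^2,$$
where the $R_i$ are the ranks of the $Y_i$. It is exactly distribution-free.

The rank estimator $\hat\beta$ is any minimizer of the convex, piecewise linear, nonnegative function
$$b\mapsto D\big((\hat W(Y_i-bc_i))_i\big).$$
In the raw case, set $\hat W=W=I$. In the whitened case, set $W=\Sigma^{-1/2}$ and $\hat W=\hat\Sigma^{-1/2}$, where $\hat\Sigma$ is the sample covariance of the least-squares residuals.

**Proposition 1.** *Let $f\in\mathcal F_d$. Let $A$ be the matrix $A(\cdot,\nu)$ for the density of $W\varepsilon_1$, and put $\mathcal J=WA^2W$. Then $A$ is symmetric and positive definite, and the following hold.*

*(a) $Q$ converges in law to the noncentral $\chi^2_{dp}(\operatorname{tr}\beta'\mathcal J\beta)$.*

*(b) The columns of $\hat\beta-\beta$ are asymptotically i.i.d. $N(0,\mathcal J^{-1})$.*

*(c) Split $\beta c_i=\beta_1c_{i1}+\beta_2c_{i2}$ with $c_{i2}\in\mathbb R^{p_2}$, and let $\tilde\beta_1=\beta_1+O_P(1)$. If $\tilde R_i$ are the raw ranks of $\hat W(Y_i-\tilde\beta_1c_{i1})$, then $|\sum_i\tilde R_ic_{i2}'|^2$ converges in law to $\chi^2_{dp_2}(\operatorname{tr}\beta_2'\mathcal J\beta_2)$.*

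Hotelling's test, the Gaussian MANOVA tests and least squares satisfy the same statements with $\Sigma^{-1}$ in place of $\mathcal J$. Thus, for $\beta\ne0$,
$$\operatorname{ARE}(f,\beta)=\frac{\operatorname{tr}\beta'\mathcal J\beta}{\operatorname{tr}\beta'\Sigma^{-1}\beta}.$$

**Theorem 2 (whitened ranks).** *Let $d\ge1$ and $f\in\mathcal F_d$.*

*(a) For $\nu=\gamma_d$,*
$$\Sigma^{-1}\preceq\mathcal J\preceq\mathcal I .$$
*Hence $\operatorname{ARE}(f,\beta)\ge1$, and the asymptotic covariance of $\hat\beta$ is at most that of least squares. The ARE equals $1$ if and only if $\operatorname{tr}\beta'\Sigma^{-1}\beta=\operatorname{tr}\beta'\mathcal I\beta$. It equals $1$ for every $\beta$ if and only if $f$ is Gaussian.*

*(b) For $\nu=\sigma_d$, we have $\operatorname{ARE}(f,\beta)>81/125$. The infimum over $d$, $f$ and $\beta$ is $81/125$.*

**Theorem 3 (raw ranks).** *Let $\nu=\gamma_d$. Fix $\Sigma\succ0$ and put $\kappa=(\lambda_{\max}(\Sigma)/\lambda_{\min}(\Sigma))^{1/2}$. Then*
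$$\inf\{\operatorname{ARE}(f,\beta):\ f\in\mathcal F_d\text{ has covariance }\Sigma,\ \beta\neq0\}=\frac{4\kappa}{(1+\kappa)^2}.$$
*In particular, the infimum over $\mathcal F_d$ is $0$ for every $d\ge2$.*

For example, if the principal standard deviations differ by a factor of ten, the worst-case efficiency is $40/121\approx0.33$.

The van der Waerden test of [6] is built differently. It first transports to the spherical uniform law, and then applies the increasing radial map onto $\gamma_d$. Call this the *radial-score test*.

**Proposition 4.** *Restrict attention to $f\in\mathcal F_d$ with $\Sigma=I$.*

*(a) With the cube as reference, $\inf_{f,\beta}\operatorname{ARE}(f,\beta)\to0$ as $d\to\infty$.*

*(b) For every $d\ge2$, the radial-score test has ARE below $1$ for some $f$ and $\beta$.*

**Independence.** Let $X_1\in\mathbb R^{d_1}$ and $X_2\in\mathbb R^{d_2}$ be independent, with mean $0$ and identity covariance. Assume their densities lie in $\mathcal F_{d_k}$ and that $E|X_k|^2|s_k(X_k)|^2<\infty$. Consider the Konijn-type alternatives (compare [9, 16])
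$$\binom{Y_1}{Y_2}=(I+n^{-1/2}N)\binom{X_1}{X_2},\qquad N=\begin{pmatrix}N_1&M\\M'&N_2\end{pmatrix},\quad M\ne0 .$$
We observe $n$ i.i.d. copies of $(\mu_k+\Sigma_k^{1/2}Y_k)_{k=1,2}$, with $\mu_k$ and $\Sigma_k\succ0$ unknown. Let $R_{ki}$ be the whitened ranks within block $k$. The statistic $n^{-1}|\sum_iR_{1i}R_{2i}'|^2$ is exactly distribution-free under independence.

**Theorem 5.** *The ARE of this test against Wilks' test is at least $1$ for Gaussian references. For spherical uniform references it exceeds $9/16$, and $9/16$ is the infimum over all densities and dimensions.*

### Standard facts used in the proofs

**(F1)** [14] If $\mu$ is absolutely continuous, there is exactly one coupling of $\mu$ and $\nu$ with cyclically monotone support. It is induced by the gradient of a convex function. Weak limits of couplings with cyclically monotone support have cyclically monotone support.

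**(F2)** [18, Thm 14.25] At almost every interior point $x$ of its domain, a convex function satisfies
$$\partial\varphi(x+y)=\nabla\varphi(x)+D^2\varphi(x)y+o(|y|),\qquad D^2\varphi(x)\succeq0 .$$

**(F3)** Finite Fisher information makes the location family differentiable in quadratic mean. Under our design conditions, the law of $(\varepsilon_i-bc_i)_i$ is then contiguous to that of $(\varepsilon_i)_i$, for each fixed $b$. See [17, Ch. 6–7] and [6, §4].

**(F4)** [10; 15, Thm 24.5] Suppose that random convex functions $L_n$ satisfy, for each $b$,
$$L_n(b)-L_n(0)=-\langle b,U_n\rangle+\tfrac12\langle b,Hb\rangle+o_P(1),$$
with $U_n=O_P(1)$ and $H\succ0$. Then their minimizers equal $H^{-1}U_n+o_P(1)$. Their subgradients at $b$ equal $-U_n+Hb+o_P(1)$, uniformly on compact sets.

## 3. The matrix inequality

Transport maps of densities in $\mathcal F_d$ can be discontinuous. We therefore begin with a one-sided integration by parts.

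**Lemma 6.** *Let $\varphi$ be convex and lower semicontinuous, and let $\Omega\neq\emptyset$ be the interior of its domain. Let $0\le G\in W^{1,1}(\mathbb R^d)$ vanish a.e. outside $\Omega$, with $\int_\Omega|\nabla\varphi||\nabla G|<\infty$. Then*
$$C=-\int_\Omega\nabla\varphi\,(\nabla G)'$$
*is symmetric, and $C\succeq\int_\Omega G\,D^2\varphi$.*

*Proof.* Suppose first that $\varphi$ is Lipschitz on $\mathbb R^d$. For $G\in C_c^\infty$ we have $C=\int\varphi\,D^2G$, which is symmetric. Symmetry extends to $W^{1,1}$ by density.

Since $(G(\cdot-th)-G)/t\to-\partial_hG$ in $L^1$,
$$h'Ch=\lim_{t\downarrow0}\int G(x)\,\frac{\partial_h\varphi(x+th)-\partial_h\varphi(x)}{t}\,dx .$$
The integrand is nonnegative by convexity. Fatou's lemma and (F2) give the inequality.

In general, put $\varphi_k(x)=\inf_y\{\varphi(y)+k|x-y|\}$. For large $k$ this function is finite, convex and $k$-Lipschitz. If $\varphi$ is differentiable at $x$ and $|\nabla\varphi(x)|<k$, then all subgradients near $x$ have norm below $k$, so $\varphi_k=\varphi$ near $x$.

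Consequently $|\nabla\varphi_k|\le|\nabla\varphi|$ a.e. on $\Omega$. Also, at almost every point of $\Omega$, the first two derivatives of $\varphi_k$ eventually equal those of $\varphi$. Since $\nabla G=0$ a.e. outside $\Omega$, dominated convergence and Fatou's lemma complete the proof. ∎

Let $w$ be the density of $\nu$. Call $(\tau,m)$ *admissible* if $\tau>0$ holds $\nu$-a.e. and
$$\tau w\in W^{1,1}(\mathbb R^d),\qquad\nabla(\tau w)=-mw,\qquad E_\nu[mm']=I .$$
Put $\theta=(E_\nu\sqrt\tau)^2$. For $\gamma_d$, the pair $\tau=1$, $m(z)=z$ is admissible, with $\theta=1$.

**Proposition 7.** *Let $X\sim f\in\mathcal F_d$ and $Z=T(X)$. The matrix $A=A(f,\nu)$ is symmetric and positive definite. If $(\tau,m)$ is admissible, then $B=E[X\,m(Z)']$ is symmetric and positive definite, and*
$$A\succeq\theta B^{-1}\succeq\theta\,\Sigma^{-1/2}.\tag{1}$$

*Proof.* Let $\psi$ be the Legendre transform of $\varphi$, so that $\partial\psi=(\partial\varphi)^{-1}$. Both $X$ and $Z$ have densities. Hence, almost surely, (F2) applies to $\varphi$ at $X$ and to $\psi$ at $Z$. It follows that $X=\nabla\psi(Z)$ and, by composing the two expansions, that $D^2\psi(Z)D^2\varphi(X)=I$. Put $H=D^2\psi(Z)\succ0$.

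Apply Lemma 6 to $(\varphi,f)$, noting that $E|T||s|<\infty$. It shows that $A$ is symmetric and
$$A\succeq E[H^{-1}]\succ0 .$$
Apply it to $(\psi,\tau w)$, noting that $E|X||m(Z)|<\infty$. It shows that $B$ is symmetric and
$$B\succeq E[\tau(Z)H]\succ0 .$$

For all vectors $h$ and $v$, expanding $|H^{-1/2}h-\sqrt\tau H^{1/2}v|^2\ge0$ gives
$$h'H^{-1}h\ge2\sqrt\tau\,h'v-\tau\,v'Hv .$$
Taking expectations yields $h'Ah\ge2\sqrt\theta\,h'v-v'Bv$. The choice $v=\sqrt\theta B^{-1}h$ proves $A\succeq\theta B^{-1}$.

Finally, $Em(Z)=0$, so
$$0\preceq\operatorname{Cov}(X-Bm(Z))=\Sigma-B^2 .$$
The matrix square root is monotone, so $B\preceq\Sigma^{1/2}$. Therefore $B^{-1}\succeq\Sigma^{-1/2}$. ∎

Efficiency involves $A^2$, and matrix inequalities cannot in general be squared. They can when one side is a multiple of $I$. This is why whitening matters.

**Lemma 8.** *The law $\sigma_d$ has an admissible pair with $\theta^2>81/125$. It also has one with $m(z)=z$ and $\theta>3/4$.*

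*Proof.* Write $z=\sqrt{3d}\,ru$, so that $w\propto r^{1-d}$ on $r<1$. For $\alpha\in\{1/3,1\}$ set
$$m=\sqrt{d(2\alpha+1)}\;r^\alpha u,\qquad \tau=d\sqrt{3(2\alpha+1)}\;r^{d-1}\int_r^1t^{\alpha+1-d}\,dt .$$
Then $E[mm']=I$, and $\nabla(\tau w)=-mw$ for $0<r<1$. The function $\tau w$ is integrable and vanishes at $r=1$. Replacing $r$ by $\max(r,\delta)$ in $\tau w$ gives Lipschitz functions that converge to it in $W^{1,1}$ as $\delta\to0$. So the pair is admissible. For $\alpha=1$ we have $m(z)=z$.

Put $q=d-2-\alpha$ and $\lambda=(\alpha+3)/2$. Then
$$\theta=\frac{\sqrt{3(2\alpha+1)}}{\lambda^2}\;d\,\ell^2,\qquad \ell=\int_0^1\lambda r^{\lambda-1}\Big(\frac{1-r^q}{q}\Big)^{1/2}dr,$$
where $(1-r^q)/q$ means $-\log r$ if $q=0$. The prefactor equals $\sqrt{81/125}$ for $\alpha=1/3$ and $3/4$ for $\alpha=1$. It remains to prove $d\ell^2>1$.

*Case $q>0$.* Put $a=\lambda/q$. A beta integral gives $\ell^2=e^{-F(a)}/q$, where
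$$F(a)=2\log\frac{\Gamma(a+3/2)}{\Gamma(a+1)\Gamma(3/2)} .$$
We have $F(0)=0$ and
$$F'(a)=\sum_{j\ge0}\frac1{(a+j+1)(a+j+\frac32)}<\sum_{j\ge0}\frac1{(a+j+\frac34)(a+j+\frac74)}=\frac1{a+\frac34}.$$
Thus $e^{F(a)}<1+4a/3$, and
$$\ell^2>\frac1{q+4\lambda/3}=\frac1{d-\alpha/3}>\frac1d .$$

*Case $q\le0$.* For $q<0$ put $a=\lambda/|q|$. A beta integral and the log-convexity of $\Gamma$ give
$$\ell^2=\frac{\pi}{4|q|}\,\frac{\Gamma(a-\frac12)^2}{\Gamma(a)^2}\ge\frac{\pi}{4|q|(a-\frac12)}=\frac{\pi}{2(d+1)} .$$
The value $q=0$ occurs only for $\alpha=1$, $d=3$, where $\ell^2=\pi/8$ meets the same bound. Hence $d\ell^2\ge\pi/3>1$ for $d\ge2$.

For $d=1$, the exact formula gives $\ell^2=\pi^2/8$ when $\alpha=1$. When $\alpha=1/3$ it gives $\ell^2=\frac{3\pi}{16}\Gamma(\frac34)^2/\Gamma(\frac54)^2=1.07\ldots$ ∎

### Proof of Theorem 2

Let $X=\Sigma^{-1/2}(\varepsilon_1-E\varepsilon_1)$. Denote its score by $s$ and its Fisher information by $\mathcal I_X=\Sigma^{1/2}\mathcal I\Sigma^{1/2}$.

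**(a)** By (1), $A\succeq I$, so $A^2\succeq I$. Also
$$0\preceq\operatorname{Cov}(s(X)-AT(X))=\mathcal I_X-A^2 .$$
Conjugating by $\Sigma^{-1/2}$ gives $\Sigma^{-1}\preceq\mathcal J\preceq\mathcal I$.

For the equality case, let $|h|=1$ and put $\delta_h=E(h'X-h'Z)^2=2-2h'Bh$. By (1),
$$|Ah|\ge h'Ah\ge h'B^{-1}h\ge\frac1{h'Bh}\ge1+\frac{\delta_h}2 .$$
Suppose that $|Ah|=1$. Then $\delta_h=0$, so $\partial_h\psi(z)=h'z$ a.e.

The domain of $\psi$ is convex and has full Gaussian measure, so it is $\mathbb R^d$. Thus $\psi(z)-(h'z)^2/2$ depends only on the projection of $z$ onto $h^\perp$. Since $X=\nabla\psi(Z)$, the variable $h'X$ is standard normal and independent of the projection of $X$ onto $h^\perp$. Hence $h's(X)=h'X$ and $h'\mathcal I_Xh=1$.

Conversely, $h'\mathcal I_Xh=1$ forces $|Ah|=1$, because $I\preceq A^2\preceq\mathcal I_X$. Applying this equivalence to the nonzero columns of $\Sigma^{-1/2}\beta$, normalized, gives the stated criterion. If equality holds in every direction, then $X=Z$ is Gaussian. If $f$ is Gaussian, then $\mathcal I=\Sigma^{-1}$.

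**(b)** By (1) and Lemma 8, $A^2\succeq\theta^2I\succ\frac{81}{125}I$.

For sharpness, take $\varepsilon_1=\rho u$, with $u$ uniform on the sphere. Let $\rho$ be independent of $u$, with distribution function $F$ and a density $k$ satisfying $\sqrt k\in C_c^\infty(0,\infty)$. Then $f\in\mathcal F_d$ and $\Sigma=(E\rho^2/d)I$, so whitening does not change $\mathcal J$. The transport map is $T(x)=\sqrt{3d}\,F(|x|)\,x/|x|$, and
$$A(f,\sigma_d)=E[DT]=\sqrt{3d}\;E\Big[\frac{k(\rho)}d+\frac{d-1}d\,\frac{F(\rho)}\rho\Big]I.\tag{2}$$
As $d\to\infty$, the ARE tends to $3E\rho^2\,(E[F(\rho)/\rho])^2$. Now let $F$ approach $r^3$ on $[0,1]$, by truncating near $0$ and smoothing. Both expectations tend to $3/5$, which gives $81/125$. ∎

## 4. Proof of Proposition 1

The following lemma is a variant of known consistency results for transport ranks [2, 5].

**Lemma 9.** *Let $X_i$ be i.i.d. with absolutely continuous law $\mu$ and transport map $T$. Let $x_{ni}$ be random points with $n^{-1}\sum_i|x_{ni}-X_i|^2=o_P(1)$. Then their raw ranks satisfy*
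$$n^{-1}\sum_i|R_{ni}-T(X_i)|^2=o_P(1).$$

*Proof.* By passing to subsequences, we may assume that the hypothesis holds almost surely. Fix a countable family of bounded Lipschitz maps $g$ that is dense in $L^2(\mu)$. Almost surely, the empirical law of the $x_{ni}$ tends to $\mu$, and the strong law holds for every $|g-T|^2(X_i)$. Fix such an outcome.

The empirical laws of $(x_{ni},R_{ni})$ are tight and have cyclically monotone support. By (F1), they converge to the law of $(X_1,T(X_1))$. The second moments of the grid converge, so
$$n^{-1}\sum_i|R_{ni}-g(x_{ni})|^2\to\|T-g\|^2_{L^2(\mu)} .$$
Since $g$ is Lipschitz, the triangle inequality gives
$$\limsup_n\Big(n^{-1}\sum_i|R_{ni}-T(X_i)|^2\Big)^{1/2}\le2\|T-g\|_{L^2(\mu)} .$$
The right side can be made arbitrarily small. ∎

We also use the permutation variance bound. If $\pi$ is a uniform permutation and $\sum_iy_i=0$, then
$$E\Big|\sum_ia_{\pi(i)}y_i'\Big|^2\le\frac1{n-1}\sum_i|a_i|^2\sum_i|y_i|^2.\tag{3}$$

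Put $X_i=W\varepsilon_i$, with score $s$ and transport map $T$. By the Lindeberg theorem, the entries of
$$\Delta_n=\sum_iT(X_i)c_i'$$
are asymptotically i.i.d. standard normal.

Let $e_i(b)=\varepsilon_i-bc_i$. In the raw case put $W_n(b)=I$. In the whitened case let $W_n(b)$ be the inverse square root of the sample covariance of $e(b)$. That covariance equals
$$\hat\Sigma+\frac1n(b-\tilde b)(b-\tilde b)',\qquad \tilde b=\sum_i\varepsilon_ic_i'=O_P(1).$$
Therefore, for fixed $b$,
$$\hat W=W+o_P(1),\qquad W_n(b)-\hat W=O_P(1/n).\tag{4}$$
Let $R_i(b)$ be the raw ranks of $W_n(b)e_i(b)$, and put $S_n(b)=\sum_iR_i(b)c_i'$.

**Step 1: representation at $b=0$.** The vectors $R_i(0)-T(X_i)$ are exchangeable. Apply (3) conditionally on their unordered values, and use Lemma 9. This gives $S_n(0)=\Delta_n+o_P(1)$.

**Step 2: pointwise linearity.** Choose maps $g_n\to T$ in $L^2$ of the law of $X_1$, with $Eg_n(X_1)=0$, each equal to a $C_c^\infty$ map plus a constant. Let $K_n$ bound their first two derivatives. By repeating terms of the sequence, we can arrange that $K_n\max_i|c_i|\to0$.

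By Step 1,
$$S_n(0)-\sum_ig_n(W\varepsilon_i)c_i'=o_P(1).$$
The left side is a statistic of $(\varepsilon_i)$ and the independent tie-breaking variables. By (F3), it remains $o_P(1)$ when evaluated at $(e_i(b))$. Taylor's formula then gives
$$S_n(b)=\sum_ig_n(X_i)c_i'-\sum_iDg_n(X_i)\,Wb\,c_ic_i'+O\Big(K_n\sum_i|c_i|^3\Big)+o_P(1).$$
The second sum has variance $O(K_n^2\sum_i|c_i|^4)\to0$. Its mean is $E[Dg_n]Wb=E[g_ns']Wb$, which tends to $AWb$. Hence
$$S_n(b)=\Delta_n-AWb+o_P(1).\tag{5}$$
Ranks are translation invariant, so $Q=|S_n(-\beta)|^2$. This proves (a).

**Step 3: quadratic expansion.** Let $L_n(b)=D((\hat We_i(b))_i)$, and let $\tilde R_i(b)$ be the raw ranks of $\hat We_i(b)$. Define
$$\eta_n(b)=\sum_i(\hat We_i(b))'\big(\tilde R_i(b)-R_i(b)\big)\ge0 .$$
The assignment $R(b)$ is optimal for $W_n(b)e(b)$. Therefore
$$\eta_n(b)\le|\hat W-W_n(b)|\,\Big(\sum_i|e_i(b)|^2\Big)^{1/2}\Big(\sum_i|\tilde R_i(b)-R_i(b)|^2\Big)^{1/2}=o_P(1),$$
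by (4) and by Lemma 9 applied to both assignments.

Using $R(b)$ as a feasible assignment at another point $b^*$ gives
$$L_n(b^*)\ge L_n(b)-\langle b^*-b,\hat WS_n(b)\rangle-\eta_n(b).$$
Apply this in both directions to consecutive points of $0,b/k,2b/k,\dots,b$. Sum the inequalities and use (5). Up to $o_P(1)$, the quantity $L_n(b)-L_n(0)+\langle b,W\Delta_n\rangle$ lies between the two numbers $\frac12(1\mp\frac1k)\langle b,WAWb\rangle$. Since $k$ is arbitrary,
$$L_n(b)-L_n(0)=-\langle b,W\Delta_n\rangle+\tfrac12\langle b,WAWb\rangle+o_P(1).$$

The point $\hat\beta-\beta$ minimizes $L_n$. By (F4) it equals $(AW)^{-1}\Delta_n+o_P(1)$, which proves (b).

Finally, $-\hat W\sum_i\tilde R_i(b)c_i'$ is a subgradient of $L_n$ at $b$. So (F4) gives, for every $K$,
$$\sup_{|b|\le K}\Big|\sum_i\tilde R_i(b)c_i'-\Delta_n+AWb\Big|=o_P(1).$$
Take $b=(\tilde\beta_1-\beta_1,\,-\beta_2)$ and read off the last $p_2$ columns. This proves (c). ∎

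## 5. Sharpness and counterexamples

### Proof of Theorem 3

Here $\mathcal J=A^2$. Put $P=\Sigma^{1/2}$.

**Lower bound.** We combine (1) with the Kantorovich inequality for squares [3], whose short proof we include. Let $a_1\le a_2$ be the extreme eigenvalues of $P^{-1}$, so that $a_2/a_1=\kappa$. Then
$$P^{-2}\preceq(a_1+a_2)P^{-1}-a_1a_2I\preceq(a_1+a_2)A-a_1a_2I\preceq\frac{(a_1+a_2)^2}{4a_1a_2}A^2 .$$
The first step is $(P^{-1}-a_1I)(a_2I-P^{-1})\succeq0$. The second is (1), and the third completes a square. This gives $\operatorname{ARE}\ge4\kappa/(1+\kappa)^2$.

**Upper bound.** If $\kappa=1$, a Gaussian $f$ attains the bound. Assume that $\kappa>1$.

Let $x$ be the normalized sum of unit eigenvectors for the smallest and largest eigenvalues of $P$. Put $u=P^{1/2}x$ and $v=P^{-1/2}x$. Then
$$Pv=u,\qquad u'v=1,\qquad uu'\preceq P,\qquad |u|^2|v|^2=K:=\frac{(1+\kappa)^2}{4\kappa}>1 .$$
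Fix $0<a<1$ and let $Z\sim\gamma_d$. For large $j$ define
$$\zeta_j(t)=\frac aj\sin(jt)-a\,e^{-j^2|u|^2/2}\,t,\qquad P_j=\big(\Sigma-E[\zeta_j(u'Z)^2]\,uu'\big)^{1/2},$$
$$X=P_jZ+\zeta_j(u'Z)\,u .$$
Write $\dot\zeta_j$ for the derivative of $\zeta_j$. We have $E\zeta_j(u'Z)=0$ and $E[Z\zeta_j(u'Z)]=u\,E\dot\zeta_j(u'Z)=0$. So $X$ has covariance exactly $\Sigma$.

The map $Z\mapsto X$ is a gradient. Its Jacobian satisfies, uniformly in $z$,
$$H_j(z)=P+a\cos(ju'z)\,uu'+o(1).$$
For large $j$ this is uniformly positive definite. The map is therefore a diffeomorphism, and its inverse is the transport map $T$, which is Lipschitz.

The score of $X$ is $H_j^{-1}(Z+\nabla\log\det H_j(Z))$, which is square integrable. So the density of $X$ lies in $\mathcal F_d$, and integration by parts gives $A=E[H_j(Z)^{-1}]$.

By the Sherman–Morrison formula,
$$(P+tuu')^{-1}=P^{-1}+\Big(\frac1{1+t}-1\Big)vv' .$$
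The variable $ju'Z$ is asymptotically uniform modulo $2\pi$. Hence, as $j\to\infty$,
$$A\to A_a:=P^{-1}+\big((1-a^2)^{-1/2}-1\big)vv',\qquad A_a^{-1}=P-\big(1-\sqrt{1-a^2}\big)uu' .$$
The minimum of the ARE over $\beta$ is $\|P^{-1}A^{-1}\|_{\rm op}^{-2}$. Letting $j\to\infty$ and then $a\to1$, it tends to $\|I-vu'\|_{\rm op}^{-2}$.

For $y=u-v/|v|^2$ we compute
$$|y|^2=\frac{K-1}{|v|^2},\qquad|(I-vu')y|^2=|u|^2(K-1).$$
Thus $\|I-vu'\|_{\rm op}^2\ge K$, and the infimum is at most $1/K$. ∎

### Proof of Proposition 4

**(a)** Fix an odd integer $k\ge3$. Let $Z$ be uniform on $(-1,1)^d$, let $h=d^{-1/2}(1,\dots,1)'$, and write $\bar z$ for the mean of the coordinates of $z$. Put $X=\nabla\psi(Z)$, where
$$\psi(z)=\sum_j\frac{(z_j-\bar z/2)^{k+1}}{k+1}+\frac L2(h'z)^2+\epsilon\sum_j\int_0^{z_j}\operatorname{artanh}t\,dt .$$
The vector $X$ is centered and has exchangeable coordinates. Its covariance therefore has one eigenvalue $v_\parallel=E(h'X)^2$ along $h$ and another, $v_\perp=\frac12E(X_1-X_2)^2$, on $h^\perp$. The second does not depend on $L$.

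First take $\epsilon=0$ and $L=1/4$, and let $d\to\infty$. Then $v_\perp\to1/(2k+1)$. Taylor expansion, together with $E[kZ_1^{k-1}]=1$, gives
$$h'X=\frac1{2\sqrt d}\sum_j(Z_j-\bar Z/2)^k+\frac{h'Z}4=\frac1{2\sqrt d}\sum_jZ_j^k+o_{L^2}(1).$$
So $v_\parallel\to1/(4(2k+1))$.

For every large $d$, we can therefore choose $\epsilon>0$ small enough that $v_\parallel<v_\perp<1/k$. Now increase $L$ until $v_\parallel=v_\perp$. The covariance is then $v_\perp I$.

We check that the Fisher information is finite. Write $H=D^2\psi=\epsilon\Lambda+C$, where $\Lambda=\operatorname{diag}(1/(1-z_j^2))$ and $C\succeq0$ has polynomial entries. The map $\nabla\psi$ is a diffeomorphism onto $\mathbb R^d$ with Lipschitz inverse, and the score of $X$ is $H^{-1}\nabla\log\det H$. Since $(H^{-1})_{jj}\le1/(\epsilon\Lambda_{jj})$, we have $\partial_j\log\det H=O(\Lambda_{jj})$. Moreover, $H^{-1}\Lambda=(I-H^{-1}C)/\epsilon$ is bounded. So the score is bounded.

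It follows that $A=\sqrt3\,E[H^{-1}]$. Since $H\succeq Lhh'$, we have $h'H^{-1}h\le1/L\le4$. Hence
$$\min_\beta\operatorname{ARE}=v_\perp\lambda_{\min}(A)^2\le48/k .$$
Rescaling $X$ to covariance $I$ does not change the ARE, and $k$ is arbitrary.

**(b)** Let $X=(X_1,X_\perp)$ have independent blocks, with $X_\perp\sim\gamma_{d-1}$. Let $X_1$ have a smooth, positive, non-Gaussian density in $\mathcal F_1$, with mean $0$ and variance $1$.

Let $F$ be the transport map of $X$ to the spherical uniform law on the unit ball. The radial score $V(X)\sim\gamma_d$ is defined by
$$F=\rho(|V|)\,V,\qquad\rho(r)=P(\chi_d^2\le r^2)/r .$$
By the asymptotic representation in [6] and Le Cam's third lemma, the ARE for a shift along the coordinate vector $e_j$, $j\ge2$, is $|E[Vs_j]|^2=|E[VX_j]|^2$.

By uniqueness, $F$ commutes with orthogonal transformations of $x_\perp$. Thus $E[VX_j]=\omega e_j$, with $\omega$ independent of $j\ge2$. Monotonicity of $F$ gives $\omega\ge0$. Cauchy–Schwarz gives $\omega\le1$, with equality only if $V_\perp=X_\perp$ almost surely.

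Suppose that equality holds. Then $V_1$ is standard normal given $X_\perp$. It is also nondecreasing in $x_1$, because $F_1$ is and $v_1\mapsto\rho(|v|)v_1$ is strictly increasing. So $V_1=t(x_1)$, where $t$ is the smooth increasing map from the law of $X_1$ to $\gamma_1$.

Since $F$ is a gradient, $\partial_2F_1=\partial_1F_2$. This reads
$$\dot\rho(|V|)\,t(x_1)\,x_2\,\big(1-\dot t(x_1)\big)=0 .$$
For large $x_2$ we have $\dot\rho(|V|)\ne0$, so $\dot t\equiv1$. Then $X_1$ is Gaussian, a contradiction. Hence the ARE is $\omega^2<1$. ∎

## 6. Proof of Theorem 5

Work first under $N=0$. Put $T_{ki}=T_k(X_{ki})$ and $a_{ki}=R_{ki}-T_{ki}$. Lemma 9 gives $n^{-1}\sum_i|a_{ki}|^2=o_P(1)$. With bars denoting sample means,
$$\sum_i(R_{1i}R_{2i}'-T_{1i}T_{2i}')=\sum_ia_{1i}R_{2i}'+\sum_i(T_{1i}-\bar T_1)a_{2i}'+n\,\bar T_1\bar a_2' .$$
Each sequence $(a_{ki})_i$ is exchangeable and independent of the other block. By (3), the first two terms on the right are $o_P(\sqrt n)$. So is the third, because $\bar T_1=O_P(n^{-1/2})$.

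Thus $n^{-1/2}\sum_iR_{1i}R_{2i}'$ is asymptotically equivalent to $n^{-1/2}\sum_iT_{1i}T_{2i}'$, whose entries are asymptotically i.i.d. standard normal. Wilks' statistic equals $|n^{-1/2}\sum_iX_{1i}X_{2i}'|^2+o_P(1)$.

Write $X=(X_1,X_2)$ and $s=(s_1,s_2)$. Our assumptions give $E|X|^2|s|^2<\infty$. The family of laws of $(I+tN)X$ is therefore differentiable in quadratic mean at $t=0$, with score $s'NX-\operatorname{tr}N$. By Le Cam's third lemma, the limiting mean of the rank matrix under the alternative is
$$E\big[T_1T_2'\,(s'NX-\operatorname{tr}N)\big]=A_1MB_2+B_1MA_2 .$$
Here $A_k$ and $B_k=E[X_kT_k']$ are the symmetric matrices of Proposition 7 for the pair with $m(z)=z$. The same computation gives $2M$ for Wilks' test. Hence
$$\operatorname{ARE}=\frac{|A_1MB_2+B_1MA_2|^2}{4|M|^2}.$$

Express $M$ in eigenbases of $B_1$ and $B_2$, with eigenvalues $b_{1i}$ and $b_{2j}$. Since $A_k\succeq\theta_kB_k^{-1}$,
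$$\langle M,\,A_1MB_2+B_1MA_2\rangle\ge\sum_{i,j}M_{ij}^2\Big(\theta_1\frac{b_{2j}}{b_{1i}}+\theta_2\frac{b_{1i}}{b_{2j}}\Big)\ge2\sqrt{\theta_1\theta_2}\,|M|^2 .$$
By Cauchy–Schwarz, $\operatorname{ARE}\ge\theta_1\theta_2$. This product is $1$ for Gaussian references. By Lemma 8 it exceeds $9/16$ for spherical uniform references.

For sharpness, give both blocks the spherical law used in (2), rescaled to identity covariance. Then $A_k=aI$ and $B_k=bI$, and the ARE is $(ab)^2$. As $d\to\infty$,
$$ab\to3\,E[F(\rho)/\rho]\;E[\rho F(\rho)] .$$
This limit tends to $3/4$ as the support of $\rho$ shrinks to $\{1\}$. ∎

## 7. Scope

The exact level of the tests of $\beta=0$ and of independence needs no moment or smoothness assumption. The efficiency statements are Pitman comparisons at a fixed density and dimension, as in the classical theorems. The constants $81/125$ and $9/16$ are optimal over all dimensions, but we do not determine the optimal Wilcoxon constants for fixed $d\ge2$. We claim no uniform dominance for homogeneity of scatter, where it already fails under ellipticity [8, §6].

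## References

1. H. Chernoff and I. R. Savage. Asymptotic normality and efficiency of certain nonparametric test statistics. *Ann. Math. Statist.* 29 (1958).
2. N. Deb, B. B. Bhattacharya and B. Sen. Pitman efficiency lower bounds for multivariate distribution-free tests based on optimal transport. arXiv:2104.01986.
3. M. Fujii, S. Izumino, R. Nakamoto and Y. Seo. Operator inequalities related to Cauchy–Schwarz and Hölder–McCarthy inequalities. *Nihonkai Math. J.* 8 (1997).
4. J. L. Gastwirth and S. S. Wolff. An elementary method for obtaining lower bounds on the asymptotic power of rank tests. *Ann. Math. Statist.* 39 (1968).
5. M. Hallin, E. del Barrio, J. Cuesta-Albertos and C. Matrán. Distribution and quantile functions, ranks and signs in dimension $d$: a measure transportation approach. *Ann. Statist.* 49 (2021).
6. M. Hallin, D. Hlubinka and Š. Hudecová. Efficient fully distribution-free center-outward rank tests for multiple-output regression and MANOVA. arXiv:2007.15496.
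7. M. Hallin and D. Paindaveine. Optimal tests for multivariate location based on interdirections and pseudo-Mahalanobis ranks. *Ann. Statist.* 30 (2002).
8. M. Hallin and D. Paindaveine. Optimal rank-based tests for homogeneity of scatter. *Ann. Statist.* 36 (2008); arXiv:0806.2963.
9. M. Hallin and D. Paindaveine. Chernoff–Savage and Hodges–Lehmann results for Wilks' test of multivariate independence. arXiv:0805.2305.
10. N. L. Hjort and D. Pollard. Asymptotics for minimisers of convex processes. Technical report, 1993.
11. J. L. Hodges and E. L. Lehmann. The efficiency of some nonparametric competitors of the $t$-test. *Ann. Math. Statist.* 27 (1956).
12. Z. Huang and B. Sen. Multivariate distribution-free nonparametric testing: generalizing Wilcoxon's tests via optimal transport. arXiv:2503.12236.
13. L. A. Jaeckel. Estimating regression coefficients by minimizing the dispersion of the residuals. *Ann. Math. Statist.* 43 (1972).
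14. R. J. McCann. Existence and uniqueness of monotone measure-preserving maps. *Duke Math. J.* 80 (1995).
15. R. T. Rockafellar. *Convex Analysis*. Princeton University Press, 1970.
16. H. Shi, M. Drton, M. Hallin and F. Han. Distribution-free tests of multivariate independence based on center-outward quadrant, Spearman, Kendall, and van der Waerden statistics. arXiv:2111.15567.
17. A. W. van der Vaart. *Asymptotic Statistics*. Cambridge University Press, 1998.
18. C. Villani. *Optimal Transport: Old and New*. Springer, 2009.
19. X. Yang and T. Wang. Multiple-output composite quantile regression through an optimal transport lens. arXiv:2402.09098.
20. Optimal transport rank regression for robust multivariate-response regression. arXiv:2611.26467.
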